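\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{NP-Hardness of Reed--Solomon Decoding\\ Just Beyond Half the Minimum Distance}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $[n,K]$ Reed--Solomon code has minimum distance $\delta=n-K+1$, and fewer than $\delta/2$ errors can be corrected in polynomial time. The known NP-hardness results, including the recent theorem of Wan and Zhang, concern radii $(1-o(1))\delta$. We show that the constant $1/2$ is optimal. For every fixed rational $1/2<\rho<1$, bounded-distance decoding at radius $\lfloor\rho\delta\rfloor$ is NP-complete under deterministic polynomial-time many-one reductions. For every constant $C$, we also prove NP-completeness when the required agreement is at least $C$ times the dimension. The codes are defined over explicitly represented extension fields, and their rates tend to $1$ and to $0$, respectively.

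The proof starts from a list-recovery problem. A Dickson polynomial with prescribed split and irreducible fibers converts the lists into a single received word. The arithmetic ingredient is a completion theorem that produces totally split polynomials with almost all coefficients equal to zero and with prescribed traces for the remaining lower coefficients. It is proved by the circle method and a Lefschetz theorem for character sums on power-sum varieties.
\end{abstract}

\section{Introduction}

The Reed--Solomon code of dimension $K$ on $n$ distinct points of a finite field consists of the value vectors of the polynomials of degree less than $K$. Its minimum distance is
\[
\delta=n-K+1,
\]
and its covering radius is $\delta-1$. In \emph{bounded-distance decoding} the input consists of the field, the evaluation points, the dimension, a received word and a radius $\tau$. The question is whether some codeword lies within Hamming distance $\tau$ of the word. Equivalently, one asks for a codeword with at least $t=n-\tau$ agreements.

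The classical decoders solve this problem for $\tau<\delta/2$ \cite{Pet,WB}. The Guruswami--Sudan algorithm \cite{GS} reaches the Johnson radius $n-\sqrt{n(K-1)}$, which is $(1/2+o(1))\delta$ when the rate tends to $1$. Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} recently reached capacity for constant-rate codes over prime fields of polynomial size; see also \cite{Jer}. In fixed characteristic, Alrabiah, Goyal and Guruswami \cite{AGG} found superpolynomial lists just past the Johnson radius at certain rates. Large lists do not by themselves make the decision problem hard.

NP-hardness has been established only near the covering radius. Write $\tau=(n-K)-d$. Guruswami and Vardy \cite{GV} treated $d=1$, and Gandikota, Ghazi and Grigorescu \cite{GGG} reached $d=\Theta(\log n/\log\log n)$. Wan and Zhang \cite{WZ} obtained $d=\lfloor n^\alpha\rfloor$ for every rational $0<\alpha<1/2$, at rate tending to $1/2$. As they point out, this progress is additive. In all of these theorems
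\[
\tau=(1-o(1))\delta\qquad\text{and}\qquad t=(1+o(1))K .
\]
For general linear codes, Dumer, Micciancio and Sudan \cite{DMS} proved hardness at $(1/2+\eps)$ times the minimum distance, under randomized reductions. Our main theorem reaches this radius for Reed--Solomon codes, deterministically.

\begin{theorem}[Main theorem]\label{thm:main}
For every fixed $\eps>0$, bounded-distance decoding of Reed--Solomon codes is NP-complete under deterministic polynomial-time many-one reductions, even on instances with
\[
\tau\le\left(\tfrac12+\eps\right)\delta .
\]
The hard codes have $\delta\le n^{1/2+\eps}$ and rate tending to $1$. They are defined over explicitly represented fields of size $2^{O(\sqrt n\log n)}$.
\end{theorem}

The hard radius is thus within a factor $1+2\eps$ of both the unique-decoding radius and the Johnson radius. Padding gives a complete classification in terms of $\tau/\delta$.

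\begin{corollary}[The threshold is $1/2$]\label{cor:threshold}
Fix a rational $0<\rho<1$. Bounded-distance decoding of Reed--Solomon codes at radius $\lfloor\rho\delta\rfloor$ is in \textup{P} if $\rho\le1/2$, and it is NP-complete if $\rho>1/2$.
\end{corollary}

The same construction gives a multiplicative statement for the agreement.

\begin{theorem}[Large agreement]\label{thm:low}
For every fixed $C$, bounded-distance decoding of Reed--Solomon codes is NP-complete under deterministic polynomial-time many-one reductions, even on instances with $t\ge CK$. The hard codes have rate tending to $0$ and are defined over fields of size $2^{O(\sqrt n\log n)}$.
\end{theorem}

As in \cite{GV,GGG,WZ}, the reduction chooses the evaluation set. We make no claim about constant rate, prime fields or polynomial-size alphabets, so there is no conflict with \cite{BCPZZ}.

The arithmetic input is Theorem~\ref{thm:completion}. Let $k/w$ be a small constant, and let $q$ be a large constant power of $p^2$, where $p\ge w^2$ is prime. The theorem says that a polynomial
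\[
T^w+f(T),\qquad f\in\F_q[T],\quad\deg f<k,
\]
can have $w$ distinct roots in a specified half of $\F_q$ while the coefficientwise trace of $f$ to $\F_{p^2}$ is prescribed arbitrarily. The trace stores the Boolean assignment, and the remaining freedom in $f$ makes the polynomial split. We take this division of labor from Wan and Zhang \cite{WZ}: a linear quotient protects soundness, and an existence theorem supplies the rest of the witness.

\paragraph{Organization.}
Section~\ref{sec:prelim} gives the list-recovery encoding, and Section~\ref{sec:history} explains the obstacle in earlier reductions. Section~\ref{sec:completion} proves the completion theorem, and Section~\ref{sec:cover} constructs the cover. Section~\ref{sec:reduction} contains the reduction. Section~\ref{sec:proofs} deduces the results above, and Section~\ref{sec:perspective} compares them with earlier work.

\section{Coding and algebraic preliminaries}\label{sec:prelim}

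\subsection{Explicit finite fields}

A field of characteristic $p$ is given by an irreducible polynomial over $\F_p$. In our reductions $p$ is polynomial in the input length. Irreducible polynomials of polynomially bounded degree can then be constructed \cite{Shoup}, and univariate polynomials over the resulting fields can be factored \cite{Ber}, in deterministic polynomial time. Bounded-distance decoding is in NP, with the message polynomial as certificate.

\subsection{Exact 1-in-3-SAT and its list-recovery encoding}

In monotone Exact 1-in-3-SAT, each clause is a set of three variables, and an assignment must make exactly one variable true in each clause. This problem is NP-complete \cite[problem LO4]{GJ}. After adding unused variables and repeating clauses, we may assume that there are $m$ variables and $m$ clauses, with $m$ larger than any given constant.

Polynomial reconstruction with several values allowed at one point was proved NP-hard over large fields by Goldreich, Rubinfeld and Sudan \cite{GRS}. We need a version over a small field at prescribed points. The quadratic congruence below is modeled on that of Manders and Adleman \cite{MA}.

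\begin{proposition}[List-recovery encoding]\label{prop:lists}
Let $m\ge2$ and $k=m^2$. Let $p$ be a prime and let $B\subseteq\F_p$ have $2k$ elements. From an instance with $m$ variables and $m$ clauses one can compute, in time polynomial in $p$, nonempty sets $R_b\subseteq\F_{p^2}$ $(b\in B)$ of size at most $p$ with the following property. The instance is satisfiable if and only if some $g\in\F_{p^2}[T]$ of degree less than $k$ has $g(b)\in R_b$ for all $b\in B$.
\end{proposition}

\begin{proof}
Take a monic irreducible $P_0\in\F_p[T]$ of degree $m$, and put $P_j(T)=P_0(T+j)$ for $1\le j\le m$. These polynomials are distinct, since their coefficients of $T^{m-1}$ differ. Their product $P$ has degree $k$ and has no root in $\F_p$.

Choose distinct $b_1,\dots,b_m\in B$. Let $a_{ij}=1$ if clause $i$ contains variable $j$, and let $a_{ij}=0$ otherwise. Interpolate $V_j\in\F_p[T]$ of degree less than $m$ with $V_j(b_i)=a_{ij}P_j(b_i)$ for all $i$. Put
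\[
V=\sum_j V_j\frac{P}{P_j},\qquad
V_{\boldsymbol z}=\sum_j z_jV_j\frac{P}{P_j}\quad(\boldsymbol z\in\{0,1\}^m).
\]
By the Chinese remainder theorem, the $V_{\boldsymbol z}$ are exactly the polynomials $g_0\in\F_p[T]$ of degree less than $k$ for which $P\mid g_0(g_0-V)$. Moreover $V_{\boldsymbol z}(b_i)=P(b_i)\sum_ja_{ij}z_j$. As $p>3$, the assignment $\boldsymbol z$ satisfies clause $i$ exactly when $V_{\boldsymbol z}(b_i)=P(b_i)$.

Fix $\theta\in\F_{p^2}\setminus\F_p$. Let $R_b$ consist of the elements
\[
y+\theta\,\frac{y\,(y-V(b))}{P(b)},
\]
where $y=P(b)$ if $b\in\{b_1,\dots,b_m\}$, and $y$ ranges over $\F_p$ otherwise. A satisfying assignment $\boldsymbol z$ gives the solution $g=V_{\boldsymbol z}+\theta V_{\boldsymbol z}(V_{\boldsymbol z}-V)/P$.

Conversely, write a solution as $g_0+\theta g_1$ with $g_0,g_1\in\F_p[T]$. The polynomial $g_0(g_0-V)-Pg_1$ has degree less than $2k$ and vanishes on $B$, so it is zero. Hence $g_0=V_{\boldsymbol z}$ for some $\boldsymbol z$. The lists at $b_1,\dots,b_m$ show that $\boldsymbol z$ satisfies every clause.
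\end{proof}

\section{Earlier hardness results and the completion bottleneck}\label{sec:history}

This section is motivation and is not used in the proofs.

Suppose that an error locator of degree $w$ has its first $h$ coefficients prescribed. This is a decoding problem with $w$ errors and minimum distance about $w+h$. To approach half the minimum distance, one needs $w$ close to $h$.

The reductions in \cite{GGG,WZ} store the Boolean instance in the prescribed coefficients. In \cite{WZ} the auxiliary roots lie on a growing number of lines over a small field, and each line contributes more than $h$ roots. Thus $w/h\to\infty$. With a single line, Wan's point count \cite{Wan} allows $w=(1+\eps)h$. But that line then realizes every target in its own field, and such a target carries no information.

We therefore set the prescribed coefficients to zero and store the instance in the $k=w-h$ free coefficients. Reading these through Proposition~\ref{prop:lists} raises two problems. First, the lists must fit into a single received word, using a negligible number of positions. Second, the locator must satisfy $2k$ list constraints with only $k$ free coefficients, and it must still split. The cover solves the first problem, and the completion theorem solves the second.

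\section{Uniform completion with prescribed trace}\label{sec:completion}

\subsection{Character sums on power-sum varieties}

A Dirichlet character modulo $W\in\F_q[T]$ is a character of $(\F_q[T]/W)^\times$, extended by zero.

\begin{proposition}\label{prop:lefschetz}
There is an absolute constant $A\ge1$ with the following property. Let $\F_q$ have characteristic $p$, and let $1\le\mu<\nu<p$. Let $\chi_1,\dots,\chi_\nu$ be Dirichlet characters modulo a monic $W$ with $1\le\deg W<p$. Then, for all $c_1,\dots,c_\mu\in\F_q$,
\[
\Biggl|\sum_{\substack{x\in\F_q^\nu\\ \sum_ix_i^j=c_j\ (1\le j\le\mu)}}\prod_{i=1}^\nu\chi_i(T-x_i)
\;-\;q^{-\mu}\sum_{x\in\F_q^\nu}\prod_{i=1}^\nu\chi_i(T-x_i)\Biggr|
\le p^{A\nu}q^{(\nu-\mu+1)/2}.
\]
\end{proposition}

The untwisted count is the one used by Wan \cite{Wan}. Sawin proved estimates of this shape for short intervals \cite{Saw1} and for squarefree progressions \cite{Saw2}. We need an interval condition together with a modulus that may have repeated factors, so we give a proof. Its method, which combines control of the boundary with affine vanishing, follows Hooley and Katz \cite{HK} and Sawin.

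We use the trace formula, Artin's affine vanishing theorem \cite[XIV, \S3]{SGA4}, relative purity \cite[XVI, 3.7]{SGA4}, and the following two bounds. Here $\ell\ne p$, the field $\overline{\mathbb Q}_\ell$ is identified with $\mathbb C$, and cohomology is taken over $\overline\F_q$.
\begin{itemize}
\item (Deligne \cite[3.3.1]{Del}.) For a lisse sheaf of finite order, the Frobenius eigenvalues on $H^i_c$ have absolute value at most $q^{i/2}$.
\item (Katz \cite[Theorem 12]{Katz}, in weakened form.) Consider a variety in affine $M$-space defined by $r\ge1$ equations of degree at most $D$, with $\sigma$ linear polynomials inverted. Consider on it the tensor product of Kummer sheaves of these linear polynomials and the Artin--Schreier sheaf of a polynomial of degree at most $D$. The total dimension of $H^*_c$ is at most $(A_1(D+\sigma))^{M+r}$, where $A_1$ is absolute.
\end{itemize}

\begin{proof}
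\emph{Step 1: the sheaves.}
Let $U$ be the affine line with the roots of $W$ removed. The Lang torsor of the algebraic group $(\F_q[T]/W)^\times$, pulled back along $x\mapsto T-x$, gives a rank-one lisse sheaf $\cL_i$ of finite order on $U$ with trace function $\chi_i(T-x)$ \cite[Sommes trig., \S1]{SGA45}.

Let $\beta$ be a root of $W$ of multiplicity $e$, and write
\[
T-x=(\beta-x)\left(1+\frac{T-\beta}{\beta-x}\right)\pmod{(T-\beta)^e}.
\]
Since $e<p$, the truncated logarithm identifies the one-units with an additive group. The coordinates of the second factor become constant multiples of $(\beta-x)^{-j}$ for $1\le j<e$. Over a finite extension of $\F_q$ we therefore have
\begin{equation}\label{eq:sheaf}
\cL_i\cong\cL_\psi\bigl(F_i(x)/W(x)\bigr)\otimes\bigotimes_{W(\beta)=0}\cL_{\rho_{i,\beta}}(\beta-x),
\qquad\deg F_i<\deg W,
\end{equation}
with one Artin--Schreier factor and at most $\deg W$ Kummer factors.

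Put $\cL=\cL_1\boxtimes\dots\boxtimes\cL_\nu$, and let $\cV\subseteq U^\nu$ be defined by the power-sum equations. Adjoin variables $z_i$ with $z_iW(x_i)=1$, so that the Artin--Schreier phase is the polynomial $\sum_i z_iF_i(x_i)$. Katz's bound then applies to both $\cV$ and $U^\nu$, with $M=2\nu$, $r\le2\nu$, $D\le p$ and $\sigma\le p^2$. Hence, for an absolute constant $A$,
\begin{equation}\label{eq:betti}
\dim H_c^*(\cV,\cL)+\dim H_c^*(U^\nu,\cL)\le p^{A\nu}.
\end{equation}

\emph{Step 2: local structure.}
Let $\cF$ be the extension of $\cL$ by zero to $\PP^\nu$. Let $\iota:Y\hookrightarrow\PP^\nu$ be defined by
\[
G_j=x_1^j+\dots+x_\nu^j-c_jx_0^j=0,\qquad1\le j\le\mu .
\]
Call a geometric point $y\in Y$ \emph{regular} if, in an affine chart around $y$, there is a coordinate projection $\pi$ such that $(G_1,\dots,G_\mu,\pi)$ is smooth at $y$ and $\cF$ is, \'etale locally at $y$, a pullback along $\pi$. We claim that all but finitely many points of $Y$ are regular.

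First let $y$ lie in the chart $x_0=1$. Put $I=\{i:W(y_i)=0\}$ and $\pi=(x_i)_{i\in I}$. The factors $\cL_i$ with $i\notin I$ are lisse near $y$, so $\cF$ is locally a pullback along $\pi$. The Jacobian matrix of the $G_j$ is $(jx_i^{j-1})$. By the Vandermonde determinant, $y$ is regular if the $y_i$ with $i\notin I$ take at least $\mu$ distinct values.

Suppose instead that they take distinct values $u_1,\dots,u_r$ with $r<\mu$ and multiplicities $m_1,\dots,m_r$. There are finitely many choices for $I$, for $(y_i)_{i\in I}$, and for the pattern of equalities. For each choice the sums $\sum_am_au_a^j$ $(1\le j\le r)$ are prescribed. This system has invertible Jacobian, because the $u_a$ are distinct and $0<m_a<p$. Its solutions are therefore isolated, and there are finitely many.

Now let $y_0=0$. Let $u_1,\dots,u_r$ be the distinct nonzero coordinates of $y$, with multiplicities $m_a$. Then $r\ge1$ and $\sum_am_au_a^j=0$ for $1\le j\le\mu$. The Vandermonde determinant forces $r\ge\mu+1$. Say $y_1\ne0$, and work in the chart $x_1=1$. Put $I=\{i\ge1:y_i=0\}$ and $\pi=(x_0,(x_i)_{i\in I})$. The coordinates outside $I\cup\{0,1\}$ take at least $\mu$ distinct values, so $(G_1,\dots,G_\mu,\pi)$ is smooth at $y$.

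For $i\ge1$ outside $I$, the functions $\beta x_0-x_i$ are units at $y$, and $(F_i/W)(x_i/x_0)$ is regular at $y$. By \eqref{eq:sheaf}, the factor $\cL_i(x_i/x_0)$ is a Kummer sheaf in $x_0$ tensored with a sheaf that is lisse at $y$. The other factors, and the conditions defining $U^\nu$ near $y$, involve only the coordinates in $\pi$. So $y$ is regular, and the claim follows.

\emph{Step 3: comparison of cohomology.}
The complement of $Y$ is the union of the $\mu$ affine open sets $\{G_j\ne0\}$, and their intersections are affine. By Artin's theorem and Mayer--Vietoris, $H^i(\PP^\nu\setminus Y,\cF)=0$ for $i\ge\nu+\mu$. Consequently
\begin{equation}\label{eq:weak}
H^i(Y,\iota^!\cF)\cong H^i(\PP^\nu,\cF)=H^i_c(U^\nu,\cL)\qquad(i>\nu+\mu).
\end{equation}
By the same argument, the higher direct images of $\cF$ under $\PP^\nu\setminus Y\hookrightarrow\PP^\nu$ vanish in degrees at least $\nu+\mu$. Hence $\iota^!\cF$ has no cohomology sheaves in degrees above $\nu+\mu$.

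Cup product with the classes of the $\mu$ divisors $G_j=0$ gives a Frobenius-equivariant map
\[
\iota^*\cF(-\mu)[-2\mu]\longrightarrow\iota^!\cF .
\]
By relative purity it is an isomorphism at every regular point, so its cone has finite support. The source lies in degree $2\mu<\nu+\mu$, so the cone has no cohomology in degrees above $\nu+\mu$. The map therefore induces isomorphisms on $H^i(Y,-)$ for $i\ge\nu+\mu+2$. Together with \eqref{eq:weak}, this gives
\[
H^i_c(\cV,\cL)\cong H_c^{i+2\mu}(U^\nu,\cL)(\mu)\qquad(i\ge\nu-\mu+2).
\]
Apply the trace formula to the two sums in the statement. The terms with $i\ge\nu-\mu+2$ cancel. By Deligne's bound, every remaining eigenvalue on either side has absolute value at most $q^{(\nu-\mu+1)/2}$. Now use \eqref{eq:betti}.
\end{proof}

\subsection{The completion theorem}

\begin{theorem}[Completion with prescribed trace]\label{thm:completion}
Let $k\ge8$ and $w\ge2k$. Let $p\ge w^2$ be prime, and let $q=p^{2s}$ with $s\ge4(A+5)w/k$. For $\gamma\in\F_q$ put
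\begin{equation}\label{eq:pool}
\cA=\{a\in\F_q:(a+\gamma)^2-4\text{ is a nonzero square in }\F_q\}.
\end{equation}
Let $\Tr$ be the trace from $\F_q$ to $\F_{p^2}$, applied to polynomials coefficientwise. Then for every $g\in\F_{p^2}[T]$ of degree less than $k$ there is an $f\in\F_q[T]$ of degree less than $k$ such that
\[
\Tr f=g\qquad\text{and}\qquad T^w+f\text{ has $w$ distinct roots in }\cA .
\]
\end{theorem}

We keep these hypotheses for the rest of the section. Note that $s\ge48$ and $p\ge256$. To make the roots distinct, we draw them from the disjoint classes
\[
C_i=\{a\in\cA:\Nm(a)=i\},\qquad1\le i\le w,
\]
where $\Nm$ is the norm to $\F_p$. Put
\[
\Omega=C_1\times\dots\times C_w,\qquad\Lambda_x=\prod_{i=1}^w(T-x_i)\quad(x\in\Omega).
\]

Let $W_0=T((T+\gamma)^2-4)$, and let $\chi_{\rm quad}$ be the quadratic character of $\F_q$. Away from the roots of $W_0$, the indicator function of $C_i$ is the average of the functions
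\[
a\longmapsto\rho\bigl(\Nm(a)/i\bigr)\,\chi_{\rm quad}\bigl((a+\gamma)^2-4\bigr)^e ,
\]
where $\rho$ runs over the characters of $\F_p^\times$ and $e\in\{0,1\}$. Thus, on all of $\F_q$, it is a linear combination of functions $\chi(T-a)$, with $\chi$ a Dirichlet character modulo $W_0$. The absolute values of the coefficients sum to at most $1$. Only $(\rho,e)=(1,0)$ gives the trivial character, since $(T+\gamma)^2-4$ has a simple nonzero root. Weil's bound for multiplicative character sums gives
\begin{equation}\label{eq:classes}
|C_i|\ge\frac{q-3}{2(p-1)}-2\sqrt q-3\ge\frac q{4p}.
\end{equation}

The first lemma says that the leading coefficients of $\Lambda_x$ are almost independent of its residue modulo a polynomial of small degree.

\begin{lemma}\label{lem:decouple}
Let $Q\in\F_q[T]$ be monic of degree $e\le k/2$, and let $1\le\mu<w-e$. Let $\Omega'\subseteq\Omega$ be defined by prescribing the coefficients of $T^{w-1},\dots,T^{w-\mu}$ in $\Lambda_x$. For every function $\Phi$ on $\F_q[T]/Q$ with $|\Phi|\le1$,
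\[
\Bigl|\sum_{x\in\Omega'}\Phi(\Lambda_x)-q^{-\mu}\sum_{x\in\Omega}\Phi(\Lambda_x)\Bigr|
\le p^{(A+1)w}q^{(w-\mu+e+1)/2}.
\]
\end{lemma}

\begin{proof}
Since $p>w$, Newton's identities turn the conditions defining $\Omega'$ into prescribed values of the first $\mu$ power sums. Partition $\Omega$ according to the set of roots of $Q$ that occur among the $x_i$. There are at most $2^e$ parts. Because the classes are disjoint, each part fixes a set $I$ of at most $e$ indices and the values $x_i$ for $i\in I$.

On such a part, $\Lambda'=\prod_{i\notin I}(T-x_i)$ is a unit modulo $Q$. Expand $\Phi(\Lambda_x)$, as a function of this unit, in Dirichlet characters modulo $Q$. By Parseval and Cauchy--Schwarz, the absolute values of the coefficients sum to at most $q^{e/2}$. Expand also the indicators of the $C_i$ with $i\notin I$. Each resulting term is covered by Proposition~\ref{prop:lefschetz}, with $W=QW_0$ and $\nu=w-|I|>\mu$, after the fixed coordinates are subtracted from the power sums. The total error is at most $2^eq^{e/2}p^{Aw}q^{(w-\mu+1)/2}$.
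\end{proof}

Fix a nontrivial additive character $\psi_0$ of $\F_{p^2}$, and put $\psi=\psi_0\circ\Tr$.

\begin{lemma}\label{lem:bilinear}
Let $Q\in\F_q[T]$ have degree $e$, where $1\le e\le k/2$. Let $\lambda$ be a linear form on $\F_q[T]/Q$ for which the pairing $(u,v)\mapsto\lambda(uv)$ is nondegenerate. Then
\[
\Bigl|\frac1{|\Omega|}\sum_{x\in\Omega}\psi(\lambda(\Lambda_x))\Bigr|\le\Bigl(\frac{8p}{\sqrt q}\Bigr)^e .
\]
\end{lemma}

\begin{proof}
Fix $x_{2e+1},\dots,x_w$. Put $H=\prod_{i>2e}(T-x_i)$, and let $r$ be the number of these coordinates that are roots of $Q$. The pairing $\lambda(Huv)$ has a radical of dimension $\deg\gcd(H,Q)=r$. By orthogonality, the matrix $(\psi(\lambda(Huv)))_{u,v}$ has operator norm $q^{(e+r)/2}$.

The products $\prod_{i\le e}(T-x_i)$ are distinct monic polynomials of degree $e$, so they are distinct modulo $Q$. By \eqref{eq:classes} there are at least $(q/4p)^e$ of them. The same holds for $\prod_{e<i\le2e}(T-x_i)$. Hence the average over $x_1,\dots,x_{2e}$ has absolute value at most $(4p)^eq^{(r-e)/2}$.

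If $C_i$ contains $e_i$ roots of $Q$, then $\sum_i e_i\le e$. The average of $q^{r/2}$ over the remaining coordinates is therefore at most
\[
\prod_i\Bigl(1+\frac{e_i\sqrt q}{|C_i|}\Bigr)\le\exp(4pe/\sqrt q)\le2^e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completion}]
Let $\lambda$ range over the $p^{2k}$ linear forms on the space of polynomials over $\F_{p^2}$ of degree less than $k$. Extend each one $\F_q$-linearly, so that $\Tr\lambda(f)=\lambda(\Tr f)$. Put
\[
S(\lambda)=\sum_{\substack{x\in\Omega\\ \deg(\Lambda_x-T^w)<k}}\psi\bigl(\lambda(\Lambda_x-T^w)\bigr).
\]
The number of $x\in\Omega$ for which $f=\Lambda_x-T^w$ has degree less than $k$ and trace $g$ equals
\begin{equation}\label{eq:fourier}
p^{-2k}\sum_\lambda S(\lambda)\,\psi_0(-\lambda(g)).
\end{equation}
We show that it is positive. Set
\[
\kappa=\lfloor k/2\rfloor,\qquad Z=q^{k-w}|\Omega|,\qquad E=p^{(A+1)w}q^{k-(\kappa-1)/2}.
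\]

Given $\lambda$, choose a monic $Q\in\F_{p^2}[T]$ of least degree $e\le\kappa$ such that
\[
\lambda(QT^j)=0\qquad(0\le j<\kappa).
\]
One exists, since these are $\kappa$ linear equations in $\kappa+1$ coefficients. Let $\lambda_Q$ be the linear form modulo $Q$ that agrees with $\lambda$ in degrees less than $e$. The two forms then agree in degrees less than $e+\kappa$. So $\eta=\lambda-\lambda_Q$ depends only on the coefficients of $T^{e+\kappa},\dots,T^{k-1}$.

The radical of the pairing $\lambda_Q(uv)$ on $\F_{p^2}[T]/Q$ is an ideal. If it were generated by a proper divisor of $Q$, that divisor would contradict the minimality of $e$. Hence the pairing is nondegenerate, and it remains so over $\F_q$.

Split $S(\lambda)$ according to the $q^{k-e-\kappa}$ values of the coefficients on which $\eta$ depends. Apply Lemma~\ref{lem:decouple} to each piece, with $\mu=w-e-\kappa$ and $\Phi(u)=\psi(\lambda_Q(u-T^w))$. The errors add up to at most
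\[
q^{k-e-\kappa}\,p^{(A+1)w}q^{(2e+\kappa+1)/2}=E .
\]
If $\eta\ne0$, the main terms cancel by orthogonality, and $|S(\lambda)|\le E$. If $\eta=0$, then
\[
\Bigl|S(\lambda)-\frac Z{|\Omega|}\sum_{x\in\Omega}\psi\bigl(\lambda_Q(\Lambda_x-T^w)\bigr)\Bigr|\le E .
\]

The case $\eta=0$, $e=0$ is that of $\lambda=0$, and its main term is $Z$. A form with $\eta=0$ and $e\ge1$ is determined by $Q$ and by $\lambda(1),\dots,\lambda(T^{e-1})$. There are at most $p^{4e}$ such forms for each $e$. By Lemma~\ref{lem:bilinear}, the absolute values of their main terms sum to at most
\[
Z\sum_{e\ge1}\bigl(8p^5/\sqrt q\bigr)^e\le Z/4 .
\]
Finally, \eqref{eq:classes} gives $Z\ge q^kp^{-2w}$. Since $\kappa-1\ge k/4$ and $2k\le w$,
\[
\frac{p^{2k}E}{Z}\le p^{(A+4)w}q^{-k/8}=p^{(A+4)w-sk/4}\le p^{-w}<\frac14 .
\]
Thus \eqref{eq:fourier} is at least $p^{-2k}Z/2>0$.
\end{proof}

\section{A cover with split and irreducible fibers}\label{sec:cover}

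Let $q=p^{2s}$ with $p$ odd, and put
\[
\Delta=\frac{q+1}2 .
\]
This integer is odd and is prime to $p$ and to $q-1$. Let $D_\Delta\in\F_p[X]$ be the Dickson polynomial of degree $\Delta$. It is monic and satisfies $D_\Delta(u+u^{-1})=u^\Delta+u^{-\Delta}$.

\begin{lemma}[Choice of the cover]\label{lem:cover}
Suppose that $2k\le p/(4\log_2q)$. In time polynomial in $q$ one can find $\gamma\in\F_q$ and a set $B\subseteq\F_p$ of size $2k$ such that
\[
\varphi(X)=D_\Delta(X)-\gamma
\]
has the following properties, with $\cA$ as in \eqref{eq:pool}.
\begin{enumerate}
\item For $a\in\cA$, the polynomial $\varphi-a$ has $\Delta$ distinct roots in $\F_{q^2}$.
\item For $b\in B$, the polynomial $\varphi-b$ is irreducible over $\F_{q^2}$.
\end{enumerate}
Moreover, $|\cA|=(q-3)/2$ and $\cA\cap B=\emptyset$.
\end{lemma}

\begin{proof}
For any $\gamma$, we have $a\in\cA$ exactly when $a+\gamma=v+v^{-1}$ with $v\in\F_q^\times\setminus\{\pm1\}$. This gives $|\cA|$. If $u^\Delta=v$, then $u+u^{-1}$ is a root of $\varphi-a$. It lies in $\F_{q^2}$ because $u^{q^2-1}=v^{2(q-1)}=1$. The $\Delta$ choices of $u$ give distinct roots, since $v\ne v^{-1}$. This proves (1).

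Call an element of $\F_q$ \emph{good} if it equals $v+v^{-1}$ for some $v\in\F_{q^2}^\times$ of order $q+1$. Euler's function satisfies $\phi(M)\ge M/(1+\log_2M)$, so there are $\phi(q+1)/2\ge q/(4\log_2q)$ good elements. Some coset $\gamma+\F_p$ therefore contains at least $2k$ of them. Find $\gamma$ by exhaustive search, and choose $B$ so that $b+\gamma$ is good for all $b\in B$.

Let $b+\gamma=v+v^{-1}$ with $v$ of order $q+1$. The integer $\Delta$ is odd, and each of its prime factors divides the order of $v$ but not the index $q-1$. Hence $X^\Delta-v$ is irreducible over $\F_{q^2}$ \cite[Theorem 3.75]{LN}. Let $u$ be one of its roots. The degree $[\F_{q^2}(u):\F_{q^2}(u+u^{-1})]$ is at most $2$ and divides $\Delta$, so it is $1$. Thus the root $u+u^{-1}$ of $\varphi-b$ has degree $\Delta$ over $\F_{q^2}$. This proves (2), and (1) and (2) together give $\cA\cap B=\emptyset$.
\end{proof}

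The irreducible fibers will hold the lists. The next lemma shows that a single agreement on such a fiber controls the whole fiber.

\begin{lemma}[Descent]\label{lem:descent}
Let $G\in\F_{q^2}[X]$.
\begin{enumerate}
\item If $b\in B$ and $G$ takes a value $y\in\F_q$ at one root of $\varphi-b$, then $G\equiv y\pmod{\varphi-b}$.
\item Suppose that $\deg G\le(k-1)\Delta$ and that $G\equiv y_b\pmod{\varphi-b}$, with $y_b\in\F_q$, for every $b\in B$. Then some $f\in\F_q[T]$ of degree less than $k$ has $f(b)=y_b$ for every $b\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from irreducibility. For (2), let $f$ interpolate the values $y_b$ at $k$ of the points of $B$. Then $G-f(\varphi)$ has degree less than $k\Delta$ and is divisible by $k$ pairwise coprime polynomials of degree $\Delta$. So $G=f(\varphi)$, and $f(b)=y_b$ for all $b\in B$.
\end{proof}

\section{The hardness reduction}\label{sec:reduction}

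\subsection{Construction of the instances}

Fix an integer $C\ge2$ and an integer $s\ge4(A+5)C$. Take an Exact 1-in-3-SAT instance with $m$ variables and $m$ clauses, padded so that $m$ is large in terms of $C$ and $s$.

\paragraph{Step 1: choose the parameters.}
Put
\[
k=m^2,\qquad w=Ck,\qquad h=w-k .
\]
Choose a prime $p$ with $w^2\le p\le2w^2$, and let $q=p^{2s}$. For large $m$, the hypotheses of Theorem~\ref{thm:completion} and Lemma~\ref{lem:cover} hold. Compute $\gamma$, $\varphi$, $\cA$ and $B$, and put $N=|\cA|=(q-3)/2$. The alphabet is
\[
\KK=\F_{q^{2\Delta}},
\]
over which $\varphi-b$ has $\Delta$ distinct roots for every $b\in B$.

\paragraph{Step 2: lift the lists.}
Compute the sets $R_b$ of Proposition~\ref{prop:lists}, and put
\[
S_b=\{y\in\F_q:\Tr y\in R_b,\ b^w+y\ne0\}.
\]
Then $1\le|S_b|\le q/p$. The total size $J=\sum_{b\in B}|S_b|$ satisfies
\begin{equation}\label{eq:J}
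2k\le J\le2kq/p<\Delta .
\end{equation}

\paragraph{Step 3: choose the evaluation points.}
The \emph{pool positions} are the $N\Delta$ roots of the polynomials $\varphi-a$ with $a\in\cA$. They lie in $\F_{q^2}$. For each $b\in B$, choose distinct roots $x_{b,y}$ of $\varphi-b$, one for each $y\in S_b$. These are the \emph{list positions}. The block length is
\[
n=N\Delta+J .
\]

\paragraph{Step 4: define the high-rate instance.}
Let $\Pi(T)=\prod_{a\in\cA}(T-a)$, and let $Y(T)$ be the quotient in the division of $\Pi$ by $T^w$. It is monic of degree $N-w$. The received value is
\[
Y(\varphi(x))\ \text{ at a pool position }x,\qquad
Y(b)-\frac{\Pi(b)}{b^w+y}\ \text{ at }x_{b,y}.
\]
The dimension and the required agreement are
\begin{equation}\label{eq:high}
K=(N-w-h-1)\Delta+1,\qquad t=(N-w)\Delta+2k .
\end{equation}

\paragraph{Step 5: define the low-rate instance.}
On the same evaluation points, the received value is
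\[
-\varphi(x)^w\ \text{ at a pool position }x,\qquad y\ \text{ at }x_{b,y}.
\]
The dimension and the required agreement are
\begin{equation}\label{eq:low}
K'=(k-1)\Delta+1,\qquad t'=w\Delta+2k .
\end{equation}

\subsection{Correctness}

\begin{theorem}[Correctness of the reduction]\label{thm:correct}
For each of the two instances, a codeword with the required agreement exists if and only if the formula is satisfiable.
\end{theorem}

\begin{proof}[Completeness]
Suppose that the formula is satisfiable, and take $g$ from Proposition~\ref{prop:lists}. Theorem~\ref{thm:completion} gives $f\in\F_q[T]$ of degree less than $k$ such that $\Tr f=g$ and $\Lambda=T^w+f$ divides $\Pi$. For $b\in B\subseteq\F_p$ we have $\Tr(f(b))=g(b)\in R_b$. Also $\Lambda(b)\ne0$, because $b\notin\cA$. Hence $f(b)\in S_b$.

In the low-rate instance, $f(\varphi)$ has degree less than $K'$. It agrees with the received word at the $w\Delta$ pool positions above the roots of $\Lambda$ and at the $2k$ positions $x_{b,f(b)}$.

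For the high-rate instance, consider the polynomial
\[
Y-\frac\Pi\Lambda=\Bigl(Y-\frac\Pi{T^w}\Bigr)+\frac{\Pi f}{T^w\Lambda}.
\]
The first term on the right has negative degree. The second has degree at most $N+k-1-2w=N-w-h-1$. So $(Y-\Pi/\Lambda)\circ\varphi$ has degree less than $K$. It agrees with the received word at the $(N-w)\Delta$ pool positions above the roots of $\Pi/\Lambda$ and at the $2k$ positions $x_{b,f(b)}$.
\end{proof}

\begin{proof}[Soundness]
It suffices to find $f\in\F_q[T]$ of degree less than $k$ with $f(b)\in S_b$ for all $b\in B$. Then $g=\Tr f$ satisfies $g(b)\in R_b$ for all $b$, and Proposition~\ref{prop:lists} applies.

Consider first the high-rate instance. Let $c\in\KK[X]$ have degree less than $K$ and at least $t$ agreements. By \eqref{eq:J}, more than $(N-w-1)\Delta\ge K$ of these are at pool positions. Both the points and the received values there lie in $\F_{q^2}$. Interpolation gives $c\in\F_{q^2}[X]$.

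Put $F=Y(\varphi)-c$. This polynomial is monic of degree $(N-w)\Delta$. An agreement at a pool position is a root of $F$, so there are at most $(N-w)\Delta$ such agreements. An agreement at $x_{b,y}$ means that
\[
F(x_{b,y})=\frac{\Pi(b)}{b^w+y}\in\F_q^\times .
\]
For fixed $b$ these values are distinct. By Lemma~\ref{lem:descent}(1), there is at most one agreement above each $b\in B$.

The two upper bounds add up to $t$, so both are attained. Hence $F$ divides $\Pi(\varphi)$, and for each $b\in B$ there is $y_b\in S_b$ with
\[
F\equiv\frac{\Pi(b)}{b^w+y_b}\pmod{\varphi-b}.
\]
The polynomial
\[
G=\frac{\Pi(\varphi)}F-\varphi^w=\frac{(\Pi-T^wY)(\varphi)+\varphi^wc}{F}
\]
therefore satisfies $G\equiv y_b\pmod{\varphi-b}$ for every $b\in B$. The numerator on the right has degree at most $(N-h-1)\Delta$, so
\[
\deg G\le(N-h-1)\Delta-(N-w)\Delta=(k-1)\Delta .
\]
Lemma~\ref{lem:descent}(2) supplies $f$.

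Now consider the low-rate instance. Let $c$ have degree less than $K'$ and at least $t'$ agreements. More than $(w-1)\Delta\ge K'$ of them are at pool positions, so again $c\in\F_{q^2}[X]$. The pool agreements are roots of $\varphi^w+c$, so there are at most $w\Delta$ of them. By Lemma~\ref{lem:descent}(1), there is at most one agreement above each $b\in B$. Both bounds are attained, and Lemma~\ref{lem:descent}(2) with $G=c$ supplies $f$.
\end{proof}

\subsection{Size and running time}

We have $p=O(m^4)$ and $q=O(m^{8s})$, where $s$ is fixed. Also $n=(1/4+o(1))q^2$. The field $\KK$ has degree $2s(q+1)$ over $\F_p$, so
\[
|\KK|=q^{q+1}=2^{O(\sqrt n\log n)} .
\]
The subfields $\F_{p^2}\subset\F_q\subset\F_{q^2}$ of $\KK$ are found by linear algebra and can be listed. The polynomial $D_\Delta$ is computed from $D_0=2$, $D_1=X$ and $D_{j+1}=XD_j-D_{j-1}$. The evaluation points are found by factoring fewer than $q$ polynomials of degree $\Delta$ over $\KK$. Every step takes deterministic time polynomial in $m$. The polynomial $f$ of Theorem~\ref{thm:completion} occurs only in the completeness proof and is never computed.

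\section{Proofs of the Reed--Solomon decoding theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C\ge\max\{2,2/\eps\}$ and use the high-rate instance. By \eqref{eq:high},
\[
\tau=n-t=w\Delta+J-2k,\qquad\delta=n-K+1=(2w-k+1)\Delta+J .
\]
Since $J<\Delta$ and $w=Ck$,
\[
\frac\tau\delta\le\frac{w+1}{2w-k}\le\frac{C+1}{2C-1}\le\frac12+\frac2C\le\frac12+\eps .
\]
We have $w\le q^{1/(4s)}$, so $\delta=O(n^{1/2+1/(8s)})$. Thus $\delta\le n^{1/2+\eps}$ for large $m$, and $K/n\to1$. Theorem~\ref{thm:correct} gives NP-hardness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
We may assume that $C\ge2$ is an integer. By \eqref{eq:low}, $t'\ge Ck\Delta\ge CK'$, and $K'/n\le k/N\to0$. Apply Theorem~\ref{thm:correct}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Let $\rho\le1/2$ and $\tau=\lfloor\rho\delta\rfloor$. If $\tau<\delta/2$, use the Welch--Berlekamp algorithm \cite{WB}. If $\tau=\delta/2$, delete each position in turn, decode the punctured code to radius $\tau-1<(\delta-1)/2$, and test the output. A codeword within distance $\tau$ is found when an error position is deleted, or at once if there are no errors.

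Let $\rho>1/2$. Start from the instance in Theorem~\ref{thm:main} with $\eps=\rho-1/2$. The integer $\tau+j-\lfloor\rho(\delta+j)\rfloor$ is at most zero for $j=0$. It increases by $0$ or $1$ when $j$ increases by $1$, and it is positive for $j>\delta/(1-\rho)$. So it vanishes for some $j=O(\delta)$.

Construct an extension $\KK(\xi)$ of degree $j+1$. Append $j$ new evaluation points $z_1,\dots,z_j\in\KK$, with received values $\xi,\dots,\xi^j$, and keep the dimension $K$. The new minimum distance is $\delta+j$. The radius $\lfloor\rho(\delta+j)\rfloor=\tau+j$ corresponds to the same agreement $t\ge K+1$.

An old solution is still a solution. Conversely, write a new solution as $c=\sum_{i=0}^j\xi^ic_i$ with $c_i\in\KK[X]$ of degree less than $K$. Suppose that $c$ agrees with the received word at $z_i$. Then $c_i(z_i)=1$, while $c_i$ vanishes at every other position of agreement. There are at least $K$ such positions, which is impossible. So all the agreements are at old positions, and $c_0$ solves the old instance.
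\end{proof}

\section{Comparison, open problems, and perspective}\label{sec:perspective}

\subsection{Comparison with earlier results}

The table lists results on the decision problem with the evaluation set as part of the input. All the reductions in it are deterministic.

\begin{center}
\small
\begin{tabular}{@{}lll@{}}
\toprule
Result & Regime & Complexity\\
\midrule
Unique decoding \cite{Pet,WB} & $\tau<\delta/2$ & polynomial time\\
Guruswami--Vardy \cite{GV} & $\tau=\delta-2$ & NP-complete\\
Gandikota--Ghazi--Grigorescu \cite{GGG} & $\tau=\delta-\Theta(\log n/\log\log n)$ & NP-complete\\
Wan--Zhang \cite{WZ} & $\tau=\delta-\Theta(n^\alpha)$, $\alpha<1/2$, $\delta\sim n/2$ & NP-complete\\
Corollary~\ref{cor:threshold} & $\tau=\lfloor\rho\delta\rfloor$, $1/2<\rho<1$ & NP-complete\\
Theorem~\ref{thm:low} & $t\ge CK$, any constant $C$ & NP-complete\\
\bottomrule
\end{tabular}
\end{center}

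The theorems of \cite{GGG,WZ} hold at constant rate, and that of \cite{GGG} holds over prime fields. Our results do not have these features. Cheng and Wan \cite{CW} obtained hardness at agreement about $4K/3$ for full-length codes, by a randomized reduction from discrete logarithms to search decoding. Theorem~\ref{thm:low} gives NP-hardness at every constant ratio, but on a constructed evaluation set.

\subsection{Where extension fields are used}

Extension fields enter twice. The trace to $\F_{p^2}$ separates the assignment from the freedom used for splitting. The irreducible fibers of $\varphi$ allow one received word to present a list of values. The second use accounts for the size of the alphabet, although all but $J<\Delta$ of the evaluation points lie in $\F_{q^2}$, a field with about $4n$ elements.

\subsection{Open problems}

The method leaves three questions unanswered.
\begin{itemize}
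\item Does the threshold $1/2$ persist over polynomial-size alphabets, or for full-length codes?
\item Is decoding NP-hard at radius $\delta/2+\delta^{1-c}$, or at agreement $K^{1+c}$, for some $c>0$? Our block length is $m^{O(C)}$, so $C$ must remain bounded.
\item At constant rate and in small characteristic, is decoding NP-hard at a linear gap below the covering radius? The algorithm of \cite{BCPZZ} needs large characteristic, while the lists constructed in \cite{AGG} have only quasipolynomial size.
\end{itemize}

\end{document}
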